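\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\be}{\mathbf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\title{Sharp interface limit and phase diagram of non-gradient Glauber--Kawasaki dynamics without the equipotential condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

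\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber--Kawasaki dynamics of non-gradient type in dimension $d\ge2$. Its hydrodynamic equation is the Allen--Cahn equation with anisotropic nonlinear diffusion $D$ and bistable reaction $f$. We assume no balance between the two phases and no attractiveness, and show that the large-scale behavior is governed by the signature of the matrix $B=\int Df$. We derive a direction-dependent Huygens principle, globally in time. If $B$ is definite, it holds for reaction strengths $1\ll K\ll N^2(\log N)^{-2/d}$ on a torus of size $N$, and this range is optimal. If $B$ is indefinite, it holds in the whole range $1\ll K\ll N^2$. We also study stationary measures at a fixed large exchange rate. For definite $B$ they all concentrate on one phase. For indefinite $B$ each phase carries a stationary measure on $\Z^d$, and this persists under small perturbations of the flip rates. The proofs rest on a hydrodynamic large deviation bound that is uniform in the volume and in the initial configuration.
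\end{abstract}

\section{Introduction}

A lattice gas whose particles diffuse rapidly, and are also created and annihilated, is described on an intermediate scale by a reaction-diffusion equation. For a general interaction the diffusion is nonlinear and anisotropic. Funaki and Park \cite{FP} found the sharp interface limit of this equation under an equipotential condition. Funaki \cite{F} transferred their result to the particle system when the strength of the reaction is at most logarithmic in the size of the system. Two questions remain. The equipotential condition consists of $d(d+1)/2$ equations, so one wants to know what happens without it. Also, in a large system rare fluctuations occur somewhere at all times, so one wants to know for which sizes and times the two phases and their interface survive. This article answers both questions, apart from a borderline case described in Remark \ref{rem:scope}.

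Let $d\ge2$ and $\T_N^d=(\Z/N\Z)^d$, where $N=\infty$ stands for $\Z^d$. For $\eta\in\{0,1\}^{\T^d_N}$, let $\eta^b$ be $\eta$ with the values at the ends of the nearest-neighbor bond $b$ exchanged, and let $\eta^x$ be $\eta$ flipped at the site $x$. For a bond or site $\sigma$ we put $F^\sigma(\eta)=F(\eta^\sigma)$ and $\pi_\sigma F=F^\sigma-F$. Translations are denoted by $\tau_x$. We study the Markov process $\eta(t)$ with generator
\begin{equation}
\mathcal L_\ell=\ell^2L_E+L_G,\qquad L_E=\sum_b c_b\pi_b,\qquad L_G=\sum_x c_x\pi_x,
\end{equation}
where $\ell$ is large. The rates $c_b(\eta)$ and $c_x(\eta)$ are strictly positive, local and translation covariant, and $c_b$ does not depend on the two occupation variables of $b$. Thus $L_E$ is reversible under the Bernoulli measures $\nu_u$, whose expectations we write as $\langle\cdot\rangle_u$. We assume neither the gradient condition nor attractiveness.

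Let $\be_i$ be the coordinate vectors, $b_i=\{0,\be_i\}$, $\zeta_i=\eta_0-\eta_{\be_i}$ and $\Gamma_F=\sum_x\tau_xF$. The symmetric diffusion matrix and the reaction term are given by
\begin{equation}\label{eq:D}
2u(1-u)\,p\cdot D(u)p=\inf_{F\text{ local}}\sum_{i=1}^d\big\langle c_{b_i}(p_i\zeta_i+\pi_{b_i}\Gamma_F)^2\big\rangle_u,
\qquad f(u)=\langle(1-2\eta_0)c_0\rangle_u .
\end{equation}
The matrix $D$ is smooth and uniformly positive definite on $[0,1]$; see \cite{Be,F}. We assume that $f$ has exactly three zeros $0<\al_-<\al<\al_+<1$, with $f'(\al_\pm)<0<f'(\al)$. We observe the process through
\[
\rho(t,v)=\eta_{\lfloor\ell v\rfloor}(t),\qquad \rho_h(t,v)=h^{-d}\int_{v+[0,h)^d}\rho(t,w)\,dw,\qquad v\in\R^d,
\]
and use the subscript $h$ in the same way for other functions. Thus $\rho_1$ is the particle density in a cube of side $\ell$. In these variables the hydrodynamic equation is
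\begin{equation}\tag{$P$}\label{P}
\partial_tu=\nabla\cdot(D(u)\nabla u)+f(u).
\end{equation}
For $N<\infty$ we put
\[
\e=\ell/N,\qquad K=\e^{-2}.
\]
Then $K\mathcal L_\ell=N^2L_E+KL_G$ is the generator of \cite{F}, and $\e$ is the interface width of \cite{FP}. The lattice spacing, the interface width and the size of the torus are separated exactly when $1\ll K\ll N^2$.

Our results are stated in terms of the symmetric matrix
\begin{equation}
B=\int_{\al_-}^{\al_+}D(u)f(u)\,du .
\end{equation}
The equipotential condition is $B=0$. For each unit vector $e$, equation \eqref{P} has a traveling wave $U_e(v\cdot e-s(e)t)$ with $U_e(\mp\infty)=\al_\pm$. Its speed $s(e)$ is continuous and even in $e$, and it has the sign of $e\cdot Be$ (see Section \ref{sec:pde}). On space and time scales $1/\e$ we therefore expect an interface with normal velocity $s(n)$, where $n$ is the normal pointing out of the dense phase $\al_+$. For a Lipschitz initial profile $u_0:\R^d/\Z^d\to[0,1]$, the level set form of this motion is
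\begin{equation}\tag{$P^0$}\label{P0}
\partial_t\phi=\mathcal H(\nabla\phi),\qquad \phi(0,\cdot)=u_0-\al,\qquad \mathcal H(p)=s(p/|p|)\,|p| .
\end{equation}
The Hamiltonian need not be convex. Problem \eqref{P0} has a unique periodic viscosity solution, which is Lipschitz continuous \cite{CL}.

The signature of $B$ also decides the fate of a droplet created by a fluctuation. If $B$ is positive definite, a large dense droplet grows in every direction, and the sparse phase $\al_-$ is only metastable. If $B$ is indefinite, a sparse droplet is crushed between two dense fronts with normals $\pm e$, where $e\cdot Be>0$. A dense droplet is crushed in the same way in another direction. Both phases should then be stable.

The aim of this article is to prove these predictions for the particle system. We first give the result on the motion of the interface. It holds at all times, whether or not the interface is smooth.

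\begin{thm}\label{thm:motion}
Let $N\to\infty$ with $1\ll K\ll N^2$, and let the $\eta_z(0)$ be independent with means $u_0(z/N)$. Let $t>0$ and $x\in\R^d$ satisfy $\pm\phi(t,x)>0$. Then
\[
\rho_1(t/\e,x/\e)\longrightarrow\al_\pm\quad\text{in probability,}
\]
provided that one of the following holds:
\begin{itemize}
\item[(a)] $K\ll N^2(\log N)^{-2/d}$;
\item[(b)] $\pm B$ has a positive eigenvalue.
\end{itemize}
In particular, for indefinite $B$ the limit holds for both phases in the whole range $1\ll K\ll N^2$.
\end{thm}

The next theorem shows that a definite $B$ selects one phase, uniformly in the volume.

\begin{thm}\label{thm:select}
Let $B$ be positive definite. For every $\delta>0$ there are $c,C,R>0$ such that, for $\ell\ge R$, $R\ell\le N\le\infty$, every initial configuration, every $v$ and every $t\ge e^{C\ell^d}$,
\begin{equation}\label{eq:conc}
\PP\big(|\rho_1(t,v)-\al_+|>\delta\big)\le e^{-c\ell^d}.
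\end{equation}
In particular, every stationary measure satisfies this bound.
\end{thm}

It follows that the order in (a) is optimal. If $N^2(\log N)^{-2/d}\ll K\ll N^2$, then $\ell^d\ll\log N$, so $t/\e\ge e^{C\ell^d}$ for large $N$. For positive definite $B$ we then have $\rho_1(t/\e,x/\e)\to\al_+$ for all $t>0$ and all $x$, whatever the sign of $\phi$.

The last theorem gives the phase transition in infinite volume at fixed $\ell$.

\begin{thm}\label{thm:coex}
Let $N=\infty$ and let $B$ have a positive eigenvalue. For every small $\delta>0$ there are $c,R>0$ with the following property. If $\ell\ge R$ and the $\eta_z(0)$ are independent with means at least $\al+\delta$, then \eqref{eq:conc} holds for all $v$ and all $t\ge R$. This remains true if the $c_x$ are replaced by any positive rates $\tilde c_x$ of bounded range with $|\tilde c_x-c_x|\le1/R$.

Consequently, if $B$ is indefinite and $\ell$ is large, the process and all its sufficiently small perturbations of this kind have two distinct stationary measures $\mu^\pm$, with $\mu^\pm(|\rho_1(v)-\al_\pm|>\delta)\le e^{-c\ell^d}$ for all $v$.
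\end{thm}

Exchanging particles and holes preserves our assumptions and changes the signs of $B$, $s$ and $\phi$. Hence each statement for $\al_+$ has a counterpart for $\al_-$, and we only prove the former.

\begin{rem}
All signatures occur arbitrarily close to the model of De Masi, Ferrari and Lebowitz \cite{DFL}. Put $m_x=2\eta_x-1$. For $\frac12<\gamma<1$ and $|\vartheta_i|<\frac12$ take
\[
c_0=1-\gamma m_0(m_{-\be_1}+m_{\be_1})+\gamma^2m_{-\be_1}m_{\be_1},\qquad
c_{b_i}=1+\vartheta_i(m_{-\be_i}+m_{2\be_i}).
\]
These exchange rates are of gradient type, so $F=0$ is optimal in \eqref{eq:D}. With $m=2u-1$ we get $f=(2\gamma-1)m-\gamma^2m^3$ and $D=\operatorname{diag}(1+2\vartheta_im)$. Thus $B$ is a positive multiple of $\operatorname{diag}(\vartheta_1,\dots,\vartheta_d)$.

More generally, suppose that a continuous change of the flip rates turns $B$ from negative to positive definite. Where the trace of $B$ vanishes, $B$ is either zero or indefinite. So, unless the equipotential condition holds there, the Maxwell point is replaced by an interval of coexistence, whose length does not shrink as $\ell\to\infty$.
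\end{rem}

\begin{rem}\label{rem:scope}
Theorem \ref{thm:motion}(a) holds for every $B$. If $B$ is semidefinite and singular, we determine neither the optimal range of $K$ nor whether the phases coexist. In particular, for $B=0$ we only show that the interface is at rest on the time scale $1/\e$. The curvature flow of \cite{FP} takes place on the longer scale $1/\e^2$ and is not treated here.
\end{rem}

The remaining sections are arranged as follows. In Section \ref{sec:pde} we construct sub-solutions of \eqref{P} from planar fronts and obtain a local rule for the advance of the dense phase. In Section \ref{sec:hydro} we show that the particles deviate from \eqref{P} in $n$ given blocks with probability at most $e^{-cn\ell^d}$. In Section \ref{sec:motion} we combine these facts in a multiscale argument and prove Theorem \ref{thm:motion}. Section \ref{sec:phase} contains the proofs of Theorems \ref{thm:select} and \ref{thm:coex}.

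We now compare with earlier work. In the balanced case with simple exchange rates, Katsoulakis and Souganidis \cite{KS} derived mean curvature flow past singularities for $K$ up to a small power of $N$. The relative entropy method gives smooth curvature flows for gradient models \cite{FT,FMST1} and, with the help of \cite{FGW}, for non-gradient models with $K\le\delta\log N$ \cite{F}. The closest result to Theorem \ref{thm:motion} is due to Funaki, van Meurs, Sethuraman and Tsunoda \cite{FMST2}. They prove Huygens' principle for linear diffusion and $K\le\delta\sqrt{\log N}$, while the interface is smooth, and they leave nonlinear diffusion open. For the corresponding limit of the semilinear equation see \cite{BSS}.

For simple exchange rates, the selection of a phase by the sign of the wave speed goes back to Durrett and Neuhauser \cite{DN}; see also \cite{BPSV}. The possibility of two stationary measures at zero speed is discussed in \cite{HD}. The duality behind \cite{DN,HD} is not available when the exchange rates depend on the configuration. That erosion of droplets at linear speed gives stability under noise is Toom's discovery for cellular automata \cite{To}. Bennett and Grinstein \cite{BG} pointed out that it leads to coexistence on open sets of parameters. The geometry that we find for indefinite $B$ is that of the squeezing automata of Lake and Ro \cite{LR}.

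Several tools are borrowed. The sub-solutions are of the type of Fife and McLeod \cite{FM}. Section \ref{sec:hydro} uses the entropy method \cite{GPV}, its localization by Fritz \cite{Fr}, and Varadhan's decomposition of closed forms as proved in \cite{FUY}. The hierarchy of errors in Section \ref{sec:motion} follows G\'acs \cite{Ga} and \cite{DRS}. Steering a path by a regularized viscosity solution is familiar from differential games \cite{KrS}. The main new estimate is Proposition \ref{prop:ld}, which takes the place of both duality and finite-range dependence.

\section{Planar fronts}\label{sec:pde}

\subsection{Traveling waves}

Put $a_e(u)=e\cdot D(u)e$. As in \cite{En}, we reduce the wave equation to the semilinear one with the bistable reaction $a_ef$. By \cite[Section 2]{FM} there is exactly one pair $(s(e),w_e)$, with $w_e$ continuous on $[\al_-,\al_+]$, positive inside and zero at both ends, such that
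\begin{equation}\label{eq:w}
\tfrac12w_e(u)^2=\int_{\al_-}^u\big(s(e)w_e-a_ef\big).
\end{equation}
Define $U_e$ by $U_e'=-w_e(U_e)/a_e(U_e)$ and $U_e(0)=\al$. Then
\begin{equation}\label{eq:tw}
(a_e(U_e)U_e')'+s(e)U_e'+f(U_e)=0,\qquad U_e(\mp\infty)=\al_\pm .
\end{equation}
Clearly $s(-e)=s(e)$. Taking $u=\al_+$ in \eqref{eq:w} gives $s(e)\int w_e=e\cdot Be$.

The pair $(s(e),w_e)$ depends continuously on $e$, in the uniform norm. Indeed, suppose $s(e)\ge0$; the other case is symmetric. Then $w_e'\ge s(e)$ on $(\al_-,\al)$, so the last identity bounds $s(e)$. By \eqref{eq:w} the $w_e^2$ are uniformly Lipschitz, and any limit $(s,w)$ solves \eqref{eq:w}. It is positive on $(\al_-,\al]$. It has no zero in $(\al,\al_+)$, since $(w^2)'$ would be negative there. Uniqueness now gives continuity.

In particular, uniformly in $e$, $|U_e'|$ is bounded, it is bounded below where $U_e$ stays away from $\al_\pm$, and $U_e(z)\to\al_\pm$ as $z\to\mp\infty$.

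\subsection{Weak solutions}

Let $\cM$ be the set of measurable functions $\R^d\to[0,1]$ with the weak$^*$ topology. It is compact. We metrize it by $\sd(u,u')=\sum_j2^{-j}|\int G_j(u-u')|$, where the $G_j\in C_c^\infty$ are dense in the unit ball of $L^1$. A \emph{weak solution} on $[0,\bar T]$ is a function $u\in C([0,\bar T];\cM)$ that satisfies \eqref{P} in distributions and has $\nabla u\in L^2((0,\bar T)\times O)$ for every bounded open set $O$.

\begin{lem}\label{lem:weak}
The following holds for every smooth $f$.
\begin{itemize}
\item[(i)] Every sequence of weak solutions has a subsequence converging to a weak solution, in $C([0,\bar T];\cM)$ and locally uniformly on $(0,\bar T]\times\R^d$.
\item[(ii)] Let $u$ be a weak solution. Let $\underline u\le1$ be smooth, with $\partial_t\underline u\le\nabla\cdot(D(\underline u)\nabla\underline u)+f(\underline u)$ on $\{\underline u>0\}$. If $\underline u\le u$ at time $t_0$, then $\underline u\le u$ at all later times.
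\end{itemize}
\end{lem}

\begin{proof}
(i) Testing \eqref{P} with $u\varphi^2$, for a cut-off $\varphi$, bounds $\nabla u$ uniformly in $L^2((0,\bar T)\times O)$. This gives equicontinuity in $\cM$. The De Giorgi--Nash estimate for bounded solutions \cite[Chapter III, \S10]{LSU} gives uniform H\"older bounds on compact subsets of $\{t>0\}$. Along a subsequence $u$ thus converges locally uniformly and $\nabla u$ weakly, and we can pass to the limit in \eqref{P}.

(ii) Put $y=\underline u-u$. Test the difference of the two relations with $\varphi\min(y_+/\delta,1)$, where $0\le\varphi\in C_c^\infty$. Write the difference of the fluxes as $D(u)\nabla y+(D(\underline u)-D(u))\nabla\underline u$. By ellipticity and Young's inequality, the term in which the derivative falls on the truncation is at most
\[
C\delta^{-1}\iint_{\{0<y<\delta\}}y^2|\nabla\underline u|^2\varphi=O(\delta).
\]
Let $\mathbf A$ be a primitive of $D$. As $\delta\to0$, the other diffusion term tends to $\iint\nabla^2\varphi:(\mathbf A(\underline u\vee u)-\mathbf A(u))$. Hence
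\[
\int y_+(t)\varphi\le C\int_{t_0}^t\!\int y_+\,(\varphi+|\nabla^2\varphi|).
\]
Since $y_+\le1$, this extends to $\varphi=\exp(-\sqrt{1+|v|^2})$. Gronwall's lemma gives $y_+=0$.
\end{proof}

Applying (ii) to $1-u$ gives the comparison with super-solutions.

\subsection{Construction of sub-solutions}

\begin{lem}\label{lem:spread}
For $a_0\in(\al,\al_+)$ and $\ka>0$ there is $C_0$ with the following property, for all $\bar T$ and all unit vectors $e$. If $u$ is a weak solution with $u(0,\cdot)\ge a_0$ on $\{v\cdot e<0\}$, then
\[
|u(t,v)-\al_+|\le\ka/2\qquad\text{for } t\ge C_0,\quad v\cdot e\le s(e)t-C_0 .
\]
\end{lem}

\begin{proof}
Let $Y(t;\xi)$ solve $Y'=f(Y)$, $Y(0)=\xi$. By Lemma \ref{lem:weak}, $Y(t;0)\le u\le Y(t;1)$. This gives the upper bound on $u$.

Write $U=U_e$. By \eqref{eq:tw}, $|U''|\le C(|U'|+|f(U)|)$. Hence, for $0\le q\le\al_-$,
\[
|(a_e(U)U')'-(a_e(U-q)U')'|\le C_1q\,(|U'|+|f(U)|).
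\]
Choose $\beta>0$ and $q_0\in(0,\al_-)$ such that $f'\le-2\beta$ and $C_1|f|\le\beta$ within distance $2q_0$ of $\al_\pm$. For $t\ge t_1$ put
\[
\underline u=U\big(v\cdot e-s(e)(t-t_1)+z(t)\big)-q(t),\qquad q=q_0e^{-\beta(t-t_1)},\quad z'=C_2q .
\]
Then
\[
\partial_t\underline u-\nabla\cdot(D(\underline u)\nabla\underline u)-f(\underline u)
\le q\Big(-(C_2-C_1)|U'|+\beta+C_1|f(U)|+\max_{[U-q,U]}f'\Big).
\]
Where $U$ is within $q_0$ of $\al_\pm$, the right side is non-positive if $C_2\ge C_1$. Elsewhere $|U'|$ is bounded below, so it is non-positive for large $C_2$.

It remains to place $\underline u$ below $u$ at time $t_1$. For large $C$, the function $Y(t;a_0)-e^{v\cdot e+Ct}$ is a sub-solution where it is positive, because the exponential is at most $1$ there. It lies below $u$ at time $0$. Hence there are $t_1$ and $R_1$ such that $u(t_1,\cdot)\ge\al_+-q_0$ on $\{v\cdot e\le-R_1\}$, and $u(t_1,\cdot)\ge Y(t_1;0)\ge\al_--q_0/2$ everywhere. Choose $z(t_1)$ with $U(z(t_1)-R_1)\le\al_-+q_0/2$. Then $\underline u\le u$ at time $t_1$, and so at all later times. Since $z$ is bounded and all constants are uniform in $e$, the lower bound follows.
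\end{proof}

We need a version that involves only a bounded region and only local averages of the initial data.

\begin{lem}\label{lem:rule}
Let $\ka\in(0,\frac12)$ and $\al+\ka<a<\al_+-2\ka$. There are $T_0\ge1/\ka$ and an integer $M\ge\sqrt d$ such that, with $h=1/M$, the following holds for all $T\in[T_0,2T_0]$ and all unit vectors $e$. The number
\[
\bar s(e)=(s(e)-\ka)T
\]
satisfies $|\bar s(e)|\le M$. If $u$ is a weak solution on $[0,2T_0]$ and
\[
u_h(0,w)\ge a-\ka\quad\text{whenever } |w|\le M \text{ and } w\cdot e\le-\bar s(e),
\]
then $|u_h(T,0)-\al_+|\le\ka$.
\end{lem}

\begin{proof}
Take $C_0\ge1$ from Lemma \ref{lem:spread} with $a_0=a-\ka$, and put $T_0=C_0/\ka$. Suppose there are counterexamples for arbitrarily large $M$. By Lemma \ref{lem:weak}(i) they have a limit $(u,e,T)$. It satisfies $u(0,\cdot)\ge a_0$ on $\{w\cdot e<-\bar s(e)\}$ and $|u(T,0)-\al_+|\ge\ka$. But a translate of Lemma \ref{lem:spread} gives $|u(T,v)-\al_+|\le\ka/2$ for $v\cdot e\le\ka T-C_0$, and this includes $v=0$.
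\end{proof}

\section{Local hydrodynamic limit}\label{sec:hydro}

In this section $f$ need not be bistable. Fix $\bar T>0$. For $z\in\Z^d$, $t\le\bar T$ and $\theta>0$, let $\mathcal A(z,t,\theta)$ be the event that no weak solution $u$ on $[0,\bar T]$ satisfies both
\[
\sd\big(\rho(0,z+\cdot),u(0)\big)<\theta\quad\text{and}\quad\sd\big(\rho(t,z+\cdot),u(t)\big)<\theta .
\]

\begin{prop}\label{prop:ld}
For all $\bar T,\theta>0$ there are $c,R>0$ with the following property. Let $\ell\ge R$, $R\ell\le N\le\infty$ and $t_*\le\bar T$. Let $S\subset\Z^d$ be a finite set contained in a cube of side $N/\ell$. Then, for every initial configuration,
\[
\PP\Big(\bigcap_{z\in S}\mathcal A(z,t_*,\theta)\Big)\le e^{-c\ell^d|S|}.
\]
The same bound holds if the $c_x$ are replaced by bounded positive rates $\tilde c_x$ of bounded range that satisfy $|\tilde c_x-c_x|\le1/R$ for all $x$ within distance $R\ell$ of $\ell S$.
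\end{prop}

It suffices to treat $N<\infty$. Indeed, between $\mathcal A(z,t,\theta)$ and $\mathcal A(z,t,\theta/2)$ lies an event depending on finitely many sites, and the finite-volume processes converge to the process on $\Z^d$ \cite[Chapter I]{Li}.

We argue by contradiction. If the proposition fails, there is a sequence of data with $R\to\infty$ and $S\ne\emptyset$ along which
\begin{equation}\label{eq:contra}
-\log\PP\Big(\bigcap_{z\in S}\mathcal A(z,t_*,\theta)\Big)=o(\ell^d|S|).
\end{equation}
All limits in this section refer to this sequence or to subsequences. We shall condition on the deviation, find a block in which the conditioning costs little entropy, and prove the hydrodynamic limit in that block.

\subsection{Change of measure}

Put $\lambda_b=\ell^2c_b$ and $\lambda_x=\tilde c_x$. For a Markov chain $\QQ$ with rates $\lambda_\sigma(\eta)r_\sigma(t,\eta)$, define
\[
I_\sigma(t)=\EE_\QQ[\lambda_\sigma\mathfrak h(r_\sigma)],\qquad\mathfrak h(r)=r\log r-r+1 .
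\]
We call $\int_0^{\bar T}I_\sigma\,dt$ the \emph{cost} of the bond or site $\sigma$. If $\QQ$ has the same initial configuration as $\PP$, then by Girsanov's formula the relative entropy $H(\QQ|\PP)$ is the sum of all costs.

\begin{lem}\label{lem:Q}
After a translation of the lattice, there are such chains $\QQ$, with $r_\sigma$ positive, bounded and piecewise smooth in $t$, for which:
\begin{itemize}
\item[(i)] $\QQ(\mathcal A(0,t_*,\theta/2))\to1$;
\item[(ii)] for each fixed $L$, the total cost in $[-L\ell,L\ell]^d$ is $o(\ell^d)$, and $\tilde c_x-c_x\to0$ uniformly there;
\item[(iii)] $\sup_{t\le\bar T}\operatorname{Var}_\QQ\int G\rho(t)\to0$ for every $G\in C_c^\infty(\R^d)$.
\end{itemize}
\end{lem}

\begin{proof}
Take a grid $\{t_j\}\subset[0,\bar T]$ of $O(\ell^{3/2})$ times, with mesh at most $\ell^{-3/2}$, that contains $0$, $t_*$ and $\bar T$. Partition $\cM$ into at most $\ell$ cells whose maximal diameter tends to $0$. Prescribe the cell of $\rho(t_j,z+\cdot)$ for all $j$ and all $z\in S$. The logarithm of the number of choices is $O(|S|\ell^{3/2}\log\ell)$, which is $o(\ell^d|S|)$ since $d\ge2$. So for some choice, its intersection $\mathcal A'$ with the event in \eqref{eq:contra} still satisfies $-\log\PP(\mathcal A')=o(\ell^d|S|)$.

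The initial configuration is deterministic, so $\mathcal A'$ has the form $\bigcap_j\{\eta(t_j)\in X_j\}$. For $\iota>0$ put $F_j=\iota+1_{X_j}(\eta(t_j))$, and let $d\QQ/d\PP$ be proportional to $\prod_jF_j$. Then $\QQ$ is Markov, with $r_\sigma=\Psi^\sigma/\Psi$, where $\Psi(t,\eta)=\EE[\prod_{t_j>t}F_j\mid\eta(t)=\eta]$. As $\iota\to0$, $\QQ$ tends to $\PP(\cdot\mid\mathcal A')$. We choose $\iota$ so small that $\QQ(\mathcal A')\to1$ and $H(\QQ|\PP)\le1-\log\PP(\mathcal A')$.

For $1\le L\le R$, a bond or site lies in at most $CL^d$ of the boxes $\ell z+[-L\ell,L\ell]^d$, $z\in S$. Hence one of these boxes has cost at most $CL^dH(\QQ|\PP)/|S|$. This is $o(\ell^d)$ if $L\to\infty$ slowly enough. We move $\lfloor\ell z\rfloor$ to the origin. The rounding shifts $\rho$ by $O(1/\ell)$, which is negligible for $\sd$. This gives (i) and (ii), and (iii) at the grid times.

An exchange changes $\int G\rho$ by $O(\ell^{-d-1})$, and a flip changes it by $O(\ell^{-d})$. Since $r\le\mathfrak h(r)+2$, the expected total variation of $\int G\rho$ between two grid times is at most $C\ell\cdot\ell^{-3/2}+o(1)$. Thus (iii) holds at all times.
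\end{proof}

\subsection{Estimate of the Dirichlet form}

We know nothing about $\QQ$ far from the origin, so the entropy production has to be localized. Let $r_0$ be an integer larger than the diameter of $b\cup\operatorname{supp}c_b$, and put $V_n=[-nr_0,nr_0]^d$. Let $\cB_n$ be the set of bonds with $b\cup\operatorname{supp}c_b\subset V_n$. Let $g_n(t)$ be the density, with respect to $\nu=\nu_{1/2}$, of the law of $\eta(t)|_{V_n}$ under $\QQ$. It is positive for $t>0$. For $b\subset V_n$ put
\[
\cD_b^n(t)=\EE_\nu\big[(\pi_b\sqrt{g_n})^2\big].
\]
This is at most $2$, and by convexity it is non-decreasing in $n$.

\begin{lem}\label{lem:dir}
Put $x_n=\ell^{2-d}\int_0^{\bar T}\sum_{b\in\cB_n}\cD_b^n\,dt$. For each fixed $L\ge1$, $x_{\lceil L\ell\rceil}$ stays bounded.
\end{lem}

\begin{proof}
Let $n\le2L\ell$, and write $g=g_n$ and $H_n=\EE_\nu[g\log g]$. Then $0\le H_n\le C\ell^d$ and
\[
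H_n'=\sum_\sigma\EE_\QQ[\lambda_\sigma r_\sigma\pi_\sigma\log g].
\]
For $\gamma>0$ we have $r\xi\le\gamma^{-1}(\mathfrak h(r)+e^{\gamma\xi}-1)$ for all real $\xi$. So the term of $\sigma$ is at most
\begin{equation}\label{eq:young}
\gamma^{-1}I_\sigma+\gamma^{-1}\EE_\QQ\big[\lambda_\sigma\big((g^\sigma/g)^\gamma-1\big)\big].
\end{equation}
For a site of $V_n$ we take $\gamma=1$ and obtain at most $I_x+C$. For $b\in\cB_n$ we take $\gamma=\frac12$ and obtain $2I_b-\ell^2\EE_\nu[c_b(\pi_b\sqrt g)^2]$.

The other bonds that meet $V_n$ belong to $\cB_{n+1}\setminus\cB_n$, and there are $O(\ell^{d-1})$ of them. For such a bond we take $\gamma=1/\ell$. Let $\tilde g$ be the marginal density on $V_n\cup b\cup\operatorname{supp}c_b$. Only a bounded number of sites has been added, so $\tilde g\le Cg$. Put $y=g^b/g$. Pairing $\eta$ with $\eta^b$ gives
\[
\EE_\nu[c_b\tilde g(y^\gamma-1)]=\EE_\nu\Big[c_b1_{\{y>1\}}\big\{\tilde g\,(y^\gamma+y^{-\gamma}-2)+(\tilde g-\tilde g^b)(1-y^{-\gamma})\big\}\Big].
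\]
For $y>1$ and $\gamma\le\frac12$ we have $y^\gamma+y^{-\gamma}-2\le C\gamma^2y$ and $1-y^{-\gamma}\le2\gamma\sqrt y$. Moreover $\tilde gy\le Cg^b$ and $\tilde g-\tilde g^b\le2\sqrt{\tilde g}\,|\pi_b\sqrt{\tilde g}|$. Hence the last expectation is at most $C\gamma^2+C\gamma(\cD_b^{n+1})^{1/2}$, and \eqref{eq:young} is at most
\[
\ell I_b+C\ell+C\ell^2(\cD_b^{n+1})^{1/2}.
\]

Call $n\in[L\ell,2L\ell]$ good if the cost of $\cB_{n+1}\setminus\cB_n$ is at most $\ell^{d-1}$. By Lemma \ref{lem:Q}(ii), eventually at least $\ell/2$ integers are good. Integrating in time and using the Cauchy--Schwarz inequality, we get for good $n$
\[
x_n\le C_1+C_1\sqrt{\ell\,(x_{n+1}-x_n)} .
\]
Suppose that $X=x_{\lceil L\ell\rceil}\ge2C_1$. The sequence $x_n$ is non-decreasing, and $x_{n+1}\ge x_n+x_n^2/(4C_1^2\ell)$ for good $n$. It therefore passes from a level $\xi\ge X$ to $2\xi$ within $1+4C_1^2\ell/\xi$ good steps. Since $x_n\le C\ell^2$, the number of good steps is at most $C\log\ell+8C_1^2\ell/X$. This must be at least $\ell/2$, so $X$ is bounded.
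\end{proof}

\subsection{Identification of the limit}

For a local function $F$ we put
\[
[F](t,v)=\EE_\QQ\big[\tau_{\lfloor\ell v\rfloor}F(\eta(t))\big].
\]
Below, $L^q_{\rm loc}$ refers to the sets $[0,\bar T]\times O$ with $O$ bounded. Given $O$, take $n=\lceil L\ell\rceil$ with $L$ large, and put $\omega_i(t,v)=\ell\,(\cD^n_{\lfloor\ell v\rfloor+b_i}(t))^{1/2}$. By Lemma \ref{lem:dir}, $\omega_i$ is bounded in $L^2([0,\bar T]\times O)$. From $\EE_\nu[g\,\pi_bF]=\EE_\nu[F(\sqrt g+\sqrt{g^b})\pi_b\sqrt g]$ we obtain
\begin{equation}\label{eq:basic}
\ell\,\big|[\pi_{b_i}F]\big|\le\omega_i\,\big(2[F^2+(F^{b_i})^2]\big)^{1/2}.
\end{equation}
This applies in particular to the current $W_i=c_{b_i}\zeta_i=-\frac12\pi_{b_i}W_i$.

Since $|r-1|\le C(\sqrt{\mathfrak h(r)}+\mathfrak h(r))$, Lemma \ref{lem:Q}(ii) gives
\[
\ell^{1-d}\int_0^{\bar T}\sum_b\EE_\QQ|r_b-1|\,dt+\ell^{-d}\int_0^{\bar T}\sum_x\EE_\QQ|r_x-1|\,dt\to0,
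\]
where the sums run over any fixed box $[-L\ell,L\ell]^d$. Hence the forward equation yields
\begin{align}
\ell^{-1}\partial_t[F]&=\ell[L_EF]+o(1),\label{eq:fast}\\
\partial_t[\eta_0]&=-\sum_i\partial_i^\ell\big(\ell[W_i]+o(1)\big)+[(1-2\eta_0)c_0]+o(1).\label{eq:cons}
\end{align}
Here $o(1)$ is meant in $L^1_{\rm loc}$, and $\partial^\ell_i$ is the backward difference quotient with step $1/\ell$.

By \eqref{eq:basic} and \eqref{eq:cons}, the functions $t\mapsto\int G[\eta_0]$ are asymptotically equicontinuous. Along a subsequence, $[\eta_0]$ thus converges to some $u$ in $C([0,\bar T];\cM)$. By Lemma \ref{lem:Q}(iii),
\begin{equation}\label{eq:lln}
\sup_{t\le\bar T}\EE_\QQ\,\sd(\rho(t),u(t))\to0 .
\end{equation}

\begin{lem}\label{lem:le}
For every local $F$, $[F]\to\langle F\rangle_u$ in $L^1_{\rm loc}$.
\end{lem}

\begin{proof}
We may assume that $F=\eta_{x_1}\cdots\eta_{x_k}$ with distinct sites. Let $\delta\in(0,1)$, and let $y_1,\dots,y_k$ be distinct sites of $[-\delta\ell,\delta\ell]^d$. One can transform $F$ into $\eta_{y_1}\cdots\eta_{y_k}$ by at most $C\delta\ell$ nearest-neighbor exchanges inside this cube. As in \eqref{eq:basic}, each exchange changes $[\,\cdot\,]$ by at most $C/\ell$ in $L^1([0,\bar T]\times O)$. Let $\bar\eta$ be the average of $\eta$ over the cube. Averaging over the $y_j$ gives
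\[
\big\|[F]-[\bar\eta^k]\big\|_{L^1([0,\bar T]\times O)}\le C\delta+o(1).
\]
By \eqref{eq:lln}, $[\bar\eta^k](t,v)$ tends to the $k$-th power of the average of $u(t)$ over $v+[-\delta,\delta]^d$. Now let $\delta\to0$.
\end{proof}

To identify the current we use the following theorem. Given $\xi=(\xi_i)\in L^2(\nu_u)^d$, put $\xi_{x+b_i}=\tau_x\xi_i$. For bonds $\beta_1,\dots,\beta_m$ let $\Sigma_0\eta=\eta$ and $\Sigma_j\eta=(\Sigma_{j-1}\eta)^{\beta_j}$. We call $\xi$ \emph{closed} if, for every such sequence, $\sum_{j=1}^m\xi_{\beta_j}\circ\Sigma_{j-1}=0$ almost surely on $\{\Sigma_m\eta=\eta\}$. Let $\mathcal E_u$ be the closure in $L^2(\nu_u)^d$ of $\{(\pi_{b_i}\Gamma_F)_i:F\text{ local}\}$, and put $\zeta^p=(p_i\zeta_i)_i$.

\begin{thm}[{\cite[Theorem 4.1]{FUY}}]\label{thm:FUY}
For $0<u<1$, every closed $\xi\in L^2(\nu_u)^d$ belongs to $\zeta^p+\mathcal E_u$ for some $p\in\R^d$.
\end{thm}

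\begin{lem}\label{lem:sol}
The limit $u$ is a weak solution.
\end{lem}

\begin{proof}
The local functions have a countable basis. By \eqref{eq:basic}, along a subsequence $\ell[\pi_{b_i}F]$ converges weakly in $L^2_{\rm loc}$ to a limit $\Xi_i(F)$ for every $F$. In particular,
\begin{equation}\label{eq:grad}
\partial_iu=\lim\ell[\eta_{\be_i}-\eta_0]=\tfrac12\Xi_i(\zeta_i)\in L^2_{\rm loc},\qquad
j_i:=\lim\ell[W_i]=-\tfrac12\Xi_i(W_i).
\end{equation}
By \eqref{eq:cons} and Lemma \ref{lem:le}, $\partial_tu=-\nabla\cdot j+f(u)$. It remains to show that $j=-D(u)\nabla u$.

By \eqref{eq:basic} and Lemma \ref{lem:le}, $|\Xi_i(F)|\le2\bar\omega_i\langle F^2\rangle_u^{1/2}$, where $\bar\omega_i$ is a weak limit of $\omega_i$. This bound, and each linear identity below, holds for all $F$ simultaneously at almost every $(t,v)$. We fix such a point. If $u\in\{0,1\}$, then $\Xi_i(F)=\Xi_i(F-\langle F\rangle_u)=0$, so both $j$ and $\nabla u$ vanish.

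Let $0<u<1$. Then $\Xi_i(F)=\langle\xi_iF\rangle_u$ for some $\xi_i\in L^2(\nu_u)$. Shifts of order $1/\ell$ do not affect weak limits, so
\begin{equation}\label{eq:xi}
\lim\ell[\pi_bF]=\langle\xi_bF\rangle_u\quad\text{for every fixed bond } b .
\end{equation}
We check that $\xi$ is closed. Let $F$ be local and supported on the cylinder set $\{\Sigma_m\eta=\eta\}$, and put $F_k=F\circ\Sigma_k^{-1}$. Then $\sum_k\pi_{\beta_k}F_{k-1}=F_m-F_0=0$. By \eqref{eq:xi}, $\langle F\sum_k\xi_{\beta_k}\circ\Sigma_{k-1}\rangle_u=0$, as required. Thus $\xi\in\zeta^p+\mathcal E_u$ for some $p$.

Equip $L^2(\nu_u)^d$ with the inner product $(\xi,\xi')=\sum_i\langle c_{b_i}\xi_i\xi_i'\rangle_u$. By \eqref{eq:fast}, $\ell[L_EF]\to0$ in distributions. Since $L_EF=-\frac12\sum_b\pi_b(c_b\pi_bF)$, we get from \eqref{eq:xi}
\[
0=\sum_b\langle c_b\xi_b\pi_bF\rangle_u=\sum_i\langle c_{b_i}\xi_i\,\pi_{b_i}\Gamma_F\rangle_u .
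\]
Hence $\xi=\Pi\zeta^p$, where $\Pi$ is the orthogonal projection onto $\mathcal E_u^\perp$.

Next, $\langle\zeta_i\pi_{b_i}\Gamma_F\rangle_u=-2\sum_x\langle\zeta_i\tau_xF\rangle_u=0$, because the sum telescopes. So \eqref{eq:grad} gives $\nabla u=u(1-u)p$. Finally, \eqref{eq:D} says that $(\Pi\zeta^p,\Pi\zeta^{p'})=2u(1-u)\,p'\cdot D(u)p$. For every $p'$ we conclude that
\[
p'\cdot j=-\tfrac12(\xi,\zeta^{p'})=-u(1-u)\,p'\cdot D(u)p=-p'\cdot D(u)\nabla u .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ld}]
By \eqref{eq:lln} and Lemma \ref{lem:sol}, $\QQ(\mathcal A(0,t_*,\theta/2))\to0$. This contradicts Lemma \ref{lem:Q}(i).
\end{proof}

\section{Motion of the interface}\label{sec:motion}

We now trace a point that is not in the dense phase backward in time. Lemma \ref{lem:rule} lets us choose the direction of each step. We use this freedom to walk around the blocks in which the particles deviate from \eqref{P}.

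\subsection{Defects and errors}\label{sec:def}

Fix $a,\ka$ as in Lemma \ref{lem:rule}, the corresponding $T_0,M,h$, and $T\in[T_0,2T_0]$. All constants are uniform in $T$. Put $\bar T=2T_0$. Choose $\theta$ such that $\sd(u,u')<\theta$ implies $|u_h-u'_h|\le\ka$ on the ball of radius $2M$ about the origin.

Let $\mathcal U\subset\R^d$ be a region in which the initial state is dense, in one of two senses:
\begin{itemize}
\item[(I1)] $\eta(0)$ is deterministic and $\rho_h(0,\cdot)\ge a$ on $\mathcal U$;
\item[(I2)] $\eta(0)$ has a product law and $\EE\rho_h(0,\cdot)\ge a+\ka$ on $\mathcal U$.
\end{itemize}
We call $(v,n)\in\R^d\times\Z$ a \emph{defect} if
\[
\begin{cases}
|\rho_h(nT,v)-\al_+|>2\ka&\text{for } n\ge1,\\
\rho_h(0,v)<a&\text{for } n=0,\\
|v-w|\le M|n|\text{ for some }w\notin\mathcal U&\text{for } n<0.
\end{cases}
\]
For $z\in\Z^d$ and $n\ge1$, we call $(z,n)$ an \emph{error} if $\mathcal A(z,T,\theta)$ occurs for the process restarted at time $(n-1)T$. We call $(z,0)$ an error if there is a defect $(v,0)$ with $v\in\mathcal U$ and $\lfloor v\rfloor=z$. There are no errors at negative times. Let $E_0$ be the set of errors.

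If $(v,n)$ is a defect and $(\lfloor v\rfloor,n)\notin E_0$, then for every unit vector $e$ there is a defect $(v',n-1)$ with
\begin{equation}\label{eq:rule}
|v'-v|\le M,\qquad(v'-v)\cdot e\le-\bar s(e).
\end{equation}
For $n\ge1$ this is the contrapositive of Lemma \ref{lem:rule}, translated to $v$. For $n\le0$ take $v'=v-Me$.

Moreover, there is $c>0$ such that, when $\ell$ and $N/\ell$ are large,
\begin{equation}\label{eq:peierls}
\PP(S\subset E_0)\le\pp^{|S|},\qquad\pp=e^{-c\ell^d},
\end{equation}
for every finite $S\subset\Z^{d+1}$ whose spatial projection lies in a cube of side $N/\ell$. For the layers $n\ge1$ this follows from Proposition \ref{prop:ld} and the Markov property. Under (I1) the layer $n=0$ has no errors. Under (I2), each error in this layer has probability at most $Ce^{-c\ell^d}$, by Hoeffding's inequality and the Lipschitz continuity of $\rho_h$. These events are independent when the sites $z$ are more than a fixed distance apart modulo $N/\ell$. This gives \eqref{eq:peierls} with a smaller $c$.

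We measure distances by $\|(v,n)\|=\max(|v|/M,|n|)$. Put
\[
A=24M+13,\qquad A'=(2M+1)(A+10)+1,
\]
and let $J\ge4M(2A'+1)/\ka$ be an integer. Define scales by $n_0=1$ and $n_{k+1}=2^kJn_k$, and put
\[
E_{k+1}=\{y\in E_k:\ 10n_k<\|y-y'\|\le4n_{k+1}\text{ for some }y'\in E_k\}.
\]
For $r\ge1$, let $\Omega(y,k,r)$ be the event that $\dist(y,E_j)>2Jn_{j+1}$ for all $j<k$, and $\dist(y,E_k)>2r$.

\begin{lem}\label{lem:sparse}
There is $C=C(d,M,J)$ such that, if $\pp\le1/C$ and $10Mn_k\le N/\ell$, then
\[
\PP(\Omega(y,k,r)^c)\le C\pp+r^{d+1}(C\pp)^{2^k}.
\]
If also $r\le Jn_{k+1}$, this probability is at most $C\pp$.
\end{lem}

\begin{proof}
We claim that if $y\in E_k$, then $E_0$ contains one of $N_k$ deterministic sets of $2^k$ points, all within distance $4(n_1+\dots+n_k)\le5n_k$ of $y$. For $k=0$ take $\{y\}$. For $y\in E_{k+1}$ take the union of the sets of $y$ and $y'$, which are disjoint since $\|y-y'\|>10n_k$. This gives $N_{k+1}\le N_k^2(12Mn_{k+1})^{d+1}$. Since $\log n_k=O(k^2)$, we get $N_k\le C^{2^k}$. By \eqref{eq:peierls}, $\PP(y\in E_j)\le(C\pp)^{2^j}$ for $j\le k$. Both assertions follow from a union bound, because $(Jn_{j+1})^{d+1}\le C^{2^j}$.
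\end{proof}

\subsection{Construction of backward paths}

We call $y$ \emph{$k$-clear} if $\dist(y,E_j)>An_j$ for all $j<k$. The next lemma is deterministic.

\begin{lem}\label{lem:move}
Suppose that $k=0$, or that $s(e_*)\ge2\ka$ for some unit vector $e_*$. Let $y=(v,n)$ be a $k$-clear defect with $\dist(y,E_k)>2n_k$. Then for every unit vector $e$ there is a $k$-clear defect $(v',n-n_k)$ with
\begin{equation}\label{eq:move}
|v'-v|\le Mn_k,\qquad(v'-v)\cdot e\le-(\bar s(e)-\ka_k)\,n_k,\qquad\ka_k=(1-2^{-k})\ka .
\end{equation}
\end{lem}

We call the passage from $y$ to $(v',n-n_k)$ a \emph{$k$-move for $e$}.

\begin{proof}
For $k=0$ this is \eqref{eq:rule}. Assume the statement for $k$, and let $y$ satisfy the hypotheses for $k+1$. We make $2^kJ$ successive $k$-moves, through points $y_0=y,y_1,y_2,\dots$ with spatial parts $v_i$.

Let $I$ be the set of points of $E_k$ within distance $2n_{k+1}$ of $y$. None of them is in $E_{k+1}$, so $I$ has diameter at most $10n_k$. The other points of $E_k$ are at distance more than $n_{k+1}\ge An_k$ from every $y_i$. If $I$ is empty, we make all moves for $e$, and we are done.

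Otherwise fix $y_*=(v_*,m_*)\in I$. If the time of $y_i$ differs from $m_*$ by more than $A'n_k$, we make a move for $e$. If not, we \emph{dodge}: we make a move for $-e_*$ if $(v_i-v_*)\cdot e_*\ge0$, and for $e_*$ otherwise. Since $s$ is even, $\bar s(\pm e_*)-\ka_k\ge\frac12$. So a dodge increases $|(v_i-v_*)\cdot e_*|$ by at least $n_k/2$.

Suppose that $y_i$ has been constructed, and let $m\le A+10$ be a positive integer. We claim that
\begin{equation}\label{eq:dodge}
i\ge2mM+1\quad\Longrightarrow\quad\|y_i-y_*\|>mn_k .
\end{equation}
If not, the last $2mM+1$ moves were all dodges, because $m+2mM+1\le A'$. Then $|v_i-v_*|>mMn_k$, a contradiction.

For $i\le24M$ we have $\|y_i-y_*\|>(A-i)n_k>12n_k$, since $y$ is $(k+1)$-clear. For larger $i$, \eqref{eq:dodge} with $m=12$ gives the same bound. Thus $\dist(y_i,E_k)>2n_k$ at every stage, and the next move is possible. By \eqref{eq:dodge} with $m=A+10$, the last point is at distance more than $An_k$ from $E_k$. It is therefore $(k+1)$-clear.

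There are at most $2A'+1$ dodges. Each exceeds the bound on $(v'-v)\cdot e$ in \eqref{eq:move} by at most $2Mn_k$. The total excess is at most $2M(2A'+1)n_k\le2^{-k-1}\ka\,n_{k+1}$, which proves \eqref{eq:move} for $k+1$.
\end{proof}

We record a consequence. Let $n\ge Jn_k$, and let $y=(v,n)$ be a defect for which $\Omega(y,k,n)$ occurs. Then $y$ is $k$-clear, and every point within distance $n$ of $y$ is at distance more than $2n_k$ from $E_k$. Under the first hypothesis of Lemma \ref{lem:move} we can thus make $\lfloor n/n_k\rfloor+1$ successive $k$-moves from $y$, choosing each direction as we go. We call this a \emph{complete path}. It ends at a defect with time in $[-n_k,-1]$, and hence within distance $Mn_k$ of a point outside $\mathcal U$.

\subsection{Proof of Theorem \ref{thm:motion}}

Extend $\phi$ by $\phi(t,\cdot)=\phi(0,\cdot)$ for $t<0$, and let $\Lambda\ge1$ be a Lipschitz constant of $\phi$. Fix $(t,x)$ and a small $\omega>0$ with $\phi(t,x)\ge4\omega$. Put
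\[
a=\al+\omega/2,\qquad\mathcal U=\{v:u_0(\e v)>\al+\omega\}.
\]
Let $\ka\le\omega/4$ be arbitrarily small, with $4\ka\Lambda t\le\omega$. In case (b) we also require $\max s\ge2\ka$. Condition (I2) holds for large $N$. Choose $T\in[T_0,2T_0]$ such that $n=t/(\e T)$ is an integer.

The density $\rho_1(t/\e,x/\e)$ is the mean of $\rho_h(nT,v)$ over $M^d$ points $v$ in $x/\e+[0,1)^d$. It therefore suffices to show, for each such $v$, that $y=(v,n)$ is a defect with probability tending to $0$. The integer $J\ge10Mt$ will be fixed below, independently of $N$.

\medskip\noindent\emph{Step 1. Choice of the scale.}
In case (a) take $k=0$. Since $n\le tN$ and $\ell^d\gg\log N$, Lemma \ref{lem:sparse} gives $\PP(\Omega(y,0,n))\to1$. In case (b) let $k$ be the largest integer with $Jn_k\le n$. Then $10Mn_k\le N/\ell$ and $n\le Jn_{k+1}$, so again $\PP(\Omega(y,k,n))\to1$. In both cases the macroscopic duration $\Delta=\e Tn_k$ of a $k$-move is at most $t/J$ for large $N$. We show that $y$ is not a defect on $\Omega(y,k,n)$.

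\medskip\noindent\emph{Step 2. Regularization of $\phi$.}
Put $\gamma=J^{-1/2}$ and, for $X\in\R\times\R^d$,
\[
\psi(X)=\max_{Z}\Big\{\phi(Z)-\frac{|Z-X|^2}{2\gamma}\Big\}.
\]
Then $\psi$ is $\Lambda$-Lipschitz and $\phi\le\psi\le\phi+\Lambda^2\gamma$. Let $Z$ be a maximizer and put $(p_0,p)=(Z-X)/\gamma$. This is a supergradient of $\phi$ at $Z$, so $|(p_0,p)|\le\Lambda$. Using $Z$ as a competitor, we get
\begin{equation}\label{eq:semi}
\psi(X')\ge\psi(X)+(p_0,p)\cdot(X'-X)-\frac{|X'-X|^2}{2\gamma}\quad\text{for all }X'.
\end{equation}
If the time of $X$ exceeds $\Lambda\gamma$, then the time of $Z$ is positive. Since $\phi$ is a viscosity sub-solution, we then have $p_0\le\mathcal H(p)$.

\medskip\noindent\emph{Step 3. Steering.}
Suppose that $y$ is a defect. We follow a complete path $(v_i,n-in_k)$ and put $X_i=(t-i\Delta,x_i)$ with $x_i=\e v_i$. At $X_i$ we take $p$ from Step 2 and make a move for $e=-p/|p|$, or for any $e$ if $p=0$. By \eqref{eq:move}, $T\ge1$ and the evenness of $s$,
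\[
|x_{i+1}-x_i|\le M\Delta,\qquad p\cdot(x_{i+1}-x_i)\ge(\mathcal H(p)-2\ka\Lambda)\Delta .
\]
As long as $t-i\Delta>\Lambda\gamma$, \eqref{eq:semi} gives
\[
\psi(X_{i+1})\ge\psi(X_i)-2\ka\Lambda\Delta-M^2\Delta^2/\gamma .
\]
There are at most $2t/\Delta$ such moves. There are at most $\Lambda\gamma/\Delta+1$ further moves, and each lowers $\psi$ by at most $2\Lambda M\Delta$.

At the start, $\psi(X_0)\ge3\omega$ for large $N$. The last $x_i$ is within $M\Delta$ of a point where $\phi(0,\cdot)\le\omega$, so at the end $\psi\le\omega+\Lambda M\Delta+\Lambda^2\gamma$. Altogether,
\[
2\omega\le4\ka\Lambda t+2M^2t\Delta/\gamma+3\Lambda^2M\gamma+3\Lambda M\Delta\le\omega+CJ^{-1/2},
\]
where $C$ does not depend on $J$ or $N$. This is false for large $J$, and the theorem is proved. \qed

\section{Selection and coexistence of the phases}\label{sec:phase}

In both proofs we take $\ka\le\delta/4$. As above, \eqref{eq:conc} at time $t=nT$ follows once each point $(v,n)$ is a defect with probability at most $Ce^{-c\ell^d}$.

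\subsection{Proof of Theorem \ref{thm:select}}

Fix $a\in(\al,\al_+)$. Choose $\ka$ so small that also $s(e)\ge2\ka$ for all $e$, and take $T=T_0$. Fix $v$. We say that a configuration contains a \emph{nucleus} if $\rho_h(w)\ge a$ for all $w$ with $|w-v|\le3M^2$.

\medskip\noindent\emph{Step 1. Creation of a nucleus.}
We claim that, from any configuration, $\eta(T)$ contains a nucleus with probability at least $e^{-C_1\ell^d}$. Consider the model with flip rates $c_x+\Lambda(1-\eta_x)$, whose reaction term is $f(u)+\Lambda(1-u)$. By Lemma \ref{lem:weak}(ii), applied to the spatially constant solution starting from $0$, all its weak solutions satisfy $u(T,\cdot)\ge a+\ka$ if $\Lambda$ is large.

We apply Proposition \ref{prop:ld} to this model, with $S=\{\lfloor v\rfloor\}$ and a small $\theta$, and obtain a constant $R'$. Let $\PP'$ use the increased rates within distance $R'\ell$ of $\ell\lfloor v\rfloor$, and the rates $c_x$ elsewhere. By the last sentence of the proposition, the event $\mathcal N$ that $\eta(T)$ contains a nucleus has $\PP'(\mathcal N)\ge\frac12$. The rates were changed by bounded factors at $O(\ell^d)$ sites, so $H(\PP'|\PP)\le C\ell^d$ on $[0,T]$. The claim follows from the entropy inequality
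\[
\PP'(\mathcal N)\log\frac1{\PP(\mathcal N)}\le\log2+H(\PP'|\PP).
\]

\medskip\noindent\emph{Step 2. Survival of a nucleus.}
Put $\bar n=\lceil e^{2C_1\ell^d}\rceil$. Suppose that $\eta(0)$ contains a nucleus, so that (I1) holds with $\mathcal U=\{|w-v|\le3M^2\}$. We claim that, for $1\le n\le\bar n$, the point $(v,n)$ is a defect with probability at most $C\pp$.

Fix $\bar k$, independent of $\ell$ and $N$, such that $\bar n^{d+1}(C\pp)^{2^{\bar k}}\le\pp$ for large $\ell$. Let $\ell$ and $N/\ell$ be so large that $\bar n\ge Jn_{\bar k}$ and $N/\ell\ge10Mn_{\bar k}$. By Lemma \ref{lem:sparse}, outside a set of probability $C\pp$ both $\Omega((v,n),\bar k,\bar n)$ and $\Omega((v,0),\bar k,\bar n)$ occur. We work on these events and suppose that $(v,n)$ is a defect.

We steer a path toward $(v,0)$. At a point $(v',m)$ with $m\ge1$, let $k\le\bar k$ be maximal with $Jn_k\le m$, or $k=0$ if $m<J$. We make a $k$-move for $e=(v'-v)/|v'-v|$, or for any $e$ if $v'=v$. We check by induction that the move is possible and preserves
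\begin{equation}\label{eq:cone}
\varrho:=|v'-v|\le3M^2+m/4 .
\end{equation}
The point $(v',m)$ is $k$-clear, because the starting point is $\bar k$-clear and $k$ does not increase along the path. By \eqref{eq:cone}, its distance from $(v,0)$ is at most $\max(m,J)$. This is at most $Jn_{k+1}$ if $k<\bar k$, and at most $\bar n$ in any case. Hence its distance from $E_k$ exceeds $2n_k$, and Lemma \ref{lem:move} applies.

Let $\varrho'$ be the spatial distance from $v$ after the move. If $\varrho\ge2M^2n_k$, then
\[
\varrho'^2\le\varrho^2-\varrho n_k+M^2n_k^2\le(\varrho-n_k/4)^2 .
\]
Otherwise $\varrho'\le3M^2n_k$. This equals $3M^2$ if $k=0$. If $k\ge1$ it is at most $(m-n_k)/4$, since $J\ge12M^2+1$. So \eqref{eq:cone} is preserved. The path reaches time $0$ at a defect inside the nucleus, which is impossible. This proves the claim.

\medskip\noindent\emph{Step 3. Conclusion.}
By Step 1, a nucleus appears at one of the times $T,2T,\dots,(\bar n-1)T$, except with probability at most $(1-e^{-C_1\ell^d})^{\bar n-1}\le\pp$. We restart the process at the first such time and use Step 2. This proves \eqref{eq:conc} at $t=\bar nT$ for every initial configuration. For larger $t$, apply the Markov property at time $t-\bar nT$. \qed

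\subsection{Proof of Theorem \ref{thm:coex}}

Take $a=\al+\delta/2$ and $\mathcal U=\R^d$, and choose $\ka$ so small that also $\max s\ge2\ka$. Then (I2) holds. By the last sentence of Proposition \ref{prop:ld}, the bound \eqref{eq:peierls} holds for the perturbed rates as well, with the same constants.

For $t\ge2JT_0$ write $t=nT$ with $T\in[T_0,2T_0]$ and $n\ge J$. Let $k$ be the largest integer with $Jn_k\le n$. On $\Omega((v,n),k,n)$, a defect at $(v,n)$ would start a complete path. No complete path exists, because there is no point outside $\mathcal U$. By Lemma \ref{lem:sparse}, $(v,n)$ is a defect with probability at most $C\pp$, uniformly in $n$. This proves \eqref{eq:conc}.

The process is Feller on a compact space, so any limit point $\mu^+$ of the time averages of its law is stationary \cite[Chapter I]{Li}. Since $\rho_1(v)$ depends on finitely many sites, $\mu^+$ satisfies the same bound. If $B$ also has a negative eigenvalue, the exchange of particles and holes gives $\mu^-$. For small $\delta$ and large $\ell$ the two bounds force $\mu^+\ne\mu^-$. \qed

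\end{document}
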